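\documentclass[11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\wt}{wt}
\newcommand{\teich}{\mathrm{Teich}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Strictness of the fundamental inequality for mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Mapping class groups, random walks, entropy, relatively hyperbolic groups.}
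\subjclass[2020]{20F65, 20F67, 57K20, 60G50}

\begin{abstract}
We study the inequality $h\le \ell v$ between entropy, drift and growth, for admissible random walks with a super-exponential moment.
We show that it is strict on every non-exceptional mapping class group, both for every word metric and for the Teichm\"uller metric.
We also show that if equality holds for a word metric with a strongly contracting element, for instance any word metric on a relatively hyperbolic group, then the group is virtually free.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{fundamental inequality} of Guivarc'h \cite{Gui} states that $h\le \ell v$. Here $h$ is the asymptotic entropy of a random walk on a group $\Gamma$, $\ell$ is its drift in a left-invariant metric, and $v$ is the exponential growth rate of balls in that metric.
Equality means that, on an exponential scale, the walk sees as many elements as the ball contains.
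Vershik asked for which groups and word metrics this can happen. See \cite{Ver}, and see \cite{VNB}, where the comparison of the three quantities for braid groups is the motivating problem.

Equality occurs for free groups and for free products of finite groups.
For hyperbolic groups, Gou\"ezel-Math\'eus-Maucourant showed, building on \cite{BHM2}, that it occurs only if the group is virtually free. See \cite[Theorem 1.5]{GMM}.
Dussaule-Gekhtman \cite{DG} excluded it for several classes of relatively hyperbolic groups.
Here we settle the question for mapping class groups, for braid groups on at least four strands, and for all relatively hyperbolic groups.

A probability distribution $\mu$ on $\Gamma$ is \emph{admissible} if its support generates $\Gamma$ as a semigroup. It has a \emph{super-exponential moment} if $\sum\mu(g)e^{M|g|}<\infty$ for all $M$, where $|g|$ is word length. This includes all finitely supported distributions. We never assume symmetry.

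The main result is the following.

\begin{theorem}\label{t:main}
Let $S$ be an oriented surface of genus $g$ with $p$ marked points, where $3g-3+p\ge2$.
Let $\mu$ be an admissible probability distribution on $\Mod(S)$ with a super-exponential moment.
Then $h<\ell v$ for the word metric of every finite generating set, and also for the Teichm\"uller metric on an orbit.
\end{theorem}

Some condition on $S$ is needed, as the mapping class group of the torus is a finite extension of $\Z/2*\Z/3$.
The proof applies to many subgroups, including those of finite index. See Theorem~\ref{t:subgroup}. From this we obtain:

\begin{corollary}\label{c:braid}
Let $n\ge4$. Then $h<\ell v$ for every word metric on the braid group $B_n$ and every admissible distribution with a super-exponential moment.
\end{corollary}

To our knowledge these statements are new even for simple random walks. The closest results for the Teichm\"uller metric say that harmonic measure is singular with respect to the Lebesgue class. See \cite{Gad} and \cite{GMT}. Singularity does not by itself give a gap between exponential rates. For cocompact Fuchsian groups, singularity for finitely supported admissible walks was proved recently by B\'enard \cite{Ben} and Kosenko-Tiozzo \cite{KT}.

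When the Cayley graph has a direction of strong contraction, we can identify the group.

\begin{theorem}\label{t:contracting}
Let $\Gamma$ be a finitely generated group, with a word metric for which some element is strongly contracting.
If $h=\ell v$ for an admissible distribution with a super-exponential moment, then $\Gamma$ is virtually free.
\end{theorem}

The hypothesis holds for every word metric on a non-elementary relatively hyperbolic group. It also holds for the standard word metric on a right-angled Artin group that is not a direct product, such as the locally free groups of \cite{VNB}. See \cite{GP} and \cite{Yan}.
Dussaule-Gekhtman proved strictness in three cases: a virtually abelian parabolic subgroup of rank at least two (for finite support), a Bowditch boundary that is a sphere of dimension at least two, and adapted metrics on free products with a nilpotent factor that is not virtually cyclic. They left the general relatively hyperbolic case open. See \cite[Sections 1.4 and 1.5]{DG}.

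Theorem~\ref{t:contracting} does not give Theorem~\ref{t:main} directly, since a pseudo-Anosov axis need not be strongly contracting in a word metric. See \cite{RV}.
We do not know whether its conclusion holds for all acylindrically hyperbolic groups, although Section~\ref{s:derivation} is valid in that generality.

\subsection{Strategy of the proof}
The starting point is the idea that Azemar-Gadre-Jeffreys \cite{AGJ} used for statistical hyperbolicity. By ergodicity of the shift, a bi-infinite sample path recurs to its tracked geodesic with a definite frequency, and this can be combined with linear progress in the curve complex.
We use recurrence times as places where a group element can be inserted into the path, or removed from it, with a predictable effect on distances.
As there are linearly many such places, counting the modified paths shows that $h=\ell v$ forces translation lengths in the Green metric to be proportional to those in the word metric. For the Teichm\"uller metric we get one of the two inequalities, and Dehn twists contradict it.

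For word metrics we follow the arithmetic approach of \cite{GMM} and \cite{DG}. For a loxodromic $f$ and large $k$, the word translation length of $f^kgf^k$ is rational, with denominator bounded independently of $g$. Hence a renormalised Green length $\Psi(g)$ takes values in an arithmetic progression.

Those papers contradict arithmeticity by a connectedness argument in the boundary. We use two other arguments.
In a mapping class group, a walk conditioned to perform a high power of a partial pseudo-Anosov map recurs to the centraliser of a Dehn twist. This makes $\Psi$ almost concave along powers of the twist. By arithmeticity it is then exactly concave, which is impossible.
In the setting of Theorem~\ref{t:contracting}, a maximum principle shows that mixed second differences of a variant of $\Psi$ vanish at infinity. This forces the Cayley graph to be a quasi-tree.

\section{Preliminaries}

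Throughout, $\Gamma$ is a non-amenable group with a word metric $d$, closed balls $B(x,R)$ and word length $|g|=d(e,g)$. The distribution $\mu$ is admissible and has a super-exponential moment. Replacing $\mu$ by $(\delta_e+\mu)/2$ halves both entropy and drift, so we assume $\mu(e)>0$. The letter $C$ denotes a constant that may change from line to line.

\subsection{Paths}
A \emph{path} is a finite sequence $p=(p_0,\dots,p_n)$ in $\Gamma$, and its \emph{steps} are the pairs $(p_i,p_{i+1})$. Let $\len(p)$ be the sum of the $d$-lengths of the steps. Let $\len_T(p)$ be the same sum over the steps longer than $T$.

Every path has a \emph{$T$-coarsening}. This is a subsequence with the same endpoints and at most $2\len(p)/T+1$ steps, each of which either has length at most $2T$ or is a step of $p$ longer than $T$. To obtain it, keep the steps longer than $T$, and cut each remaining stretch into pieces of total length in $(T,2T]$ and at most one shorter piece.

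\subsection{The Green metric}
Let $(g_i)_{i\in\Z}$ be independent with law $\mu$. Let $(w_n)_{n\in\Z}$ be the sample path given by $w_0=e$ and $w_n=w_{n-1}g_n$.
The \emph{weight} of a path is $\wt(p)=\prod\mu(p_i^{-1}p_{i+1})$. The Green function $G(x,y)$ is the total weight of the paths from $x$ to $y$. The \emph{Green metric} is
\[
d_\mu(x,y)=-\log\big(G(x,y)/G(e,e)\big),\qquad |g|_\mu=d_\mu(e,g).
\]
So $e^{-d_\mu(x,y)}$ is the probability that the walk from $x$ ever hits $y$. The Green metric satisfies the triangle inequality but need not be symmetric. By Blach\`ere-Ha\"issinsky-Mathieu \cite{BHM1}, $|w_n|_\mu/n\to h$ almost surely. We write $\tau(g)=\lim|g^n|/n$ and $\tau_\mu(g)=\lim|g^n|_\mu/n$.

There are constants $0<c_0\le1\le C_0$ with the following two properties. First, admissibility gives the Harnack inequality
\begin{equation}\label{e:harnack}
G(x',y')\le e^{C_0(d(x,x')+d(y,y'))}G(x,y).
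\end{equation}
Second, for every $M\ge 0$ and all $T$ large enough in terms of $M$,
\begin{equation}\label{e:weight}
\sum_{p\colon x\to y}\wt(p)\,e^{c_0\len(p)+M\len_T(p)}\le C_0\qquad\text{for all }x,y.
\end{equation}
Indeed, by Kesten's theorem convolution by $\mu$ has norm $\varrho<1$ on $\ell^2(\Gamma)$. For $c_0$ small and $T$ large, the function $\mu(s)\exp(c_0|s|+M|s|\mathbf 1_{|s|>T})$ is within $(1-\varrho)/2$ of $\mu$ in $\ell^1$. So the left side of \eqref{e:weight} is at most $2/(1-\varrho)$. In particular $|g|_\mu\ge c_0|g|-\log C_0$.

The \emph{bridge} from $x$ to $y$ is the random path from $x$ to $y$ with law $\Prob_{x,y}=\wt/G(x,y)$. Its expected number of visits to $z$ is
\[
N_{x,y}(z)=G(x,z)G(z,y)/G(x,y).
\]
By \eqref{e:harnack}, if the bridge meets $B(z,R)$ with probability at least $1/2$, then $N_{x,y}(z)$ has a positive lower bound depending only on $R$.

For $U\subset\Gamma$ let $F_U(x,z)$ be the probability that the walk from $x$ first enters $U$ at $z$. Then
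\begin{equation}\label{e:entry}
\sum_{z\in U}F_U(x,z)G(z,y)=G(x,y)\,\Prob_{x,y}(\text{the bridge meets }U).
\end{equation}
Put $r(z)=G(z,y')/G(z,y)$. If the bridges from $x$ to $y$ and from $x$ to $y'$ each meet $U$ with probability at least $1-\eta$, then \eqref{e:entry} gives
\begin{equation}\label{e:sandwich}
(1-\eta)\inf_U r\le r(x)\le(1-\eta)^{-1}\sup_U r.
\end{equation}

\subsection{Acylindrical actions}
We assume that $\Gamma$ acts non-elementarily and \emph{acylindrically} on a countable $\delta$-hyperbolic graph $X$. Acylindricity means that for each $E$, boundedly many elements move both of two sufficiently distant points by at most $E$. See \cite{Osi}. The action of $\Mod(S)$ on the curve graph $\cC(S)$ is an example. See \cite{MM1} and \cite{Bow}.

Fix a vertex $o$. For $x,y,z\in\Gamma$ we write $d_X(x,y)$ and $(x,y)_z$ for the distance and the Gromov product of the orbit points $xo,yo,zo$. We may assume $d_X\le C_0d$. A loxodromic element $\phi$ has fixed points $\phi^\pm\in\partial X$ and stable translation length $\tau_X(\phi)>0$.

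Suppose that $(x_{i-1},x_{i+1})_{x_i}\le R$ for $0<i<n$, and that $d_X(x_i,x_{i+1})>2(R+\delta)$ for $0<i<n-1$. The usual induction gives $(x_0,x_{i+1})_{x_i}\le R+\delta$, and hence
\begin{equation}\label{e:local}
d_X(x_0,x_n)\ge\sum_{i<n}d_X(x_i,x_{i+1})-2(n-1)(R+\delta).
\end{equation}

Fix a loxodromic element $f$, and put
\[
g^{(k)}=f^kgf^k.
\]
We call $g$ \emph{transverse} if $gf^+\ne f^-$, that is, if $(f^{-a},gf^b)_e$ is bounded for $a,b\ge0$. If $g$ is not transverse then $gf^ng^{-1}=f^{-n}$ for some $n>0$, so $|g^{(k)}|$ is bounded in $k$. See \cite[Section 6.1]{DGO}.

Let $g$ be transverse. Reading the periodic word $\cdots(f^kgf^k)(f^kgf^k)\cdots$ in the letters $f,g$ gives a sequence $(z_i)_{i\in\Z}$ with $z_{(2k+1)j}=(g^{(k)})^j$. We call it the \emph{axis} of $g^{(k)}$. Apply \eqref{e:local} with break points just before the letters $g$. For $k$ large in terms of $g$, we get
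\begin{equation}\label{e:axis}
d_X(z_a,z_b)\ge c_f(b-a)-C_g\qquad\text{for all }a<b,
\end{equation}
where $c_f=\tau_X(f)/2$ and $C_g$ does not depend on $k$. In particular $g^{(k)}$ is loxodromic.

\subsection{Two consequences of equality}
By a diagonal argument, we fix an infinite set $\cK$ of positive integers such that the limit
\[
\Psi(g)=\lim_{k\to\infty,\ k\in\cK}\big(|g^{(k)}|_\mu-2|f^k|_\mu\big)\in[-\infty,|g|_\mu]
\]
exists for all $g\in\Gamma$. It equals $-\infty$ if $g$ is not transverse.

\begin{definition}[Proportionality property]
The distribution $\mu$ has the proportionality property if $\tau_\mu(\phi)=v\tau(\phi)$ for every loxodromic $\phi$.
\end{definition}

\begin{definition}[Arithmeticity property]
The distribution $\mu$ has the arithmeticity property if $\Psi$ is finite on transverse elements and there is $\alpha>0$ such that $\Psi(g)-\Psi(g')\in\alpha\Z$ for all transverse $g,g'$.
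\end{definition}

We derive both properties from $h=\ell v$ in Section~\ref{s:derivation}, and deduce the theorems in Section~\ref{s:strict}.

\section{Derivation of the Proportionality and Arithmeticity Properties}\label{s:derivation}

\subsection{Linear progress}
We begin with a form of the super-linear divergence used by Mathieu-Sisto \cite{MS}.

\begin{lemma}\label{l:divergence}
There is $L$ such that for every $T$ there is $R$ with the following property. Let $p,q$ be paths from $x$ to $y$, with $n$ steps in total. Call a step exceptional if it is longer than $2T$, or if it is a step of $p$ that starts within distance $R$ of a point of $q$. Then
\[
d_X(x,y)\le Ln+\sum_{(z,z')\text{ exceptional}}d_X(z,z').
\]
\end{lemma}

\begin{proof}
Let $I$ be a geodesic from $xo$ to $yo$, and let $\bar z$ be a vertex of $I$ closest to $zo$. There is $E=E(\delta)$ such that the segment $[\bar z,\bar z']\subset I$ has length at most $d_X(z,z')+E$ and, if longer than $E$, lies within $E$ of every geodesic from $zo$ to $z'o$. Choose $L_1>E$ so that only finitely many elements move both of two given points at distance at least $L_1-2E$ by at most $4E$.

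The projections of the points of $p$ and $q$ cut $I$ into at most $n$ intervals. Each interval lies in $[\bar z,\bar z']$ for a step $(z,z')$ of $p$, and in $[\bar w,\bar w']$ for a step $(w,w')$ of $q$. Suppose that the interval is longer than $L_1$ and that both steps have length at most $2T$.

Fix a geodesic from $o$ to $so$ for each $s\in B(e,2T)$, and let $P$ be the finite set of their vertices. There are $a,a',b,b'\in P$ such that $za,wb$ are within $E$ of one end of the interval and $za',wb'$ are within $E$ of the other. So $z^{-1}w$ sends $b,b'$ within $2E$ of $a,a'$. By the choice of $L_1$, finitely many elements do this. Hence $d(z,w)\le R$ for a constant $R=R(T)$.

Thus every interval longer than $L_1$ lies in the projection of an exceptional step. The lemma follows with $L=L_1+E$.
\end{proof}

Let $\kappa\ge1$. A \emph{$\kappa$-chain with gap $J$} is a path $(z_i)$, indexed by an interval containing $0$ and $1$, such that
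\begin{itemize}
\item $d(z_i,z_{i+1})\le\kappa$ for $i\ne0$, while $d(z_0,z_1)=J$ and $d_X(z_0,z_1)\le\kappa$;
\item $d_X(z_a,z_b)\ge(b-a)/\kappa-\kappa$ whenever $a\le0<b$.
\end{itemize}
We call $z_0$ the \emph{centre}. For bounded $J$, the next proposition is an inequality of Ancona type. Compare \cite{Anc}, \cite{MS} and \cite{CDG}.

\begin{proposition}\label{p:chain}
For all $\kappa$ and $\eta>0$ there are $T$ and $C$ such that the following holds for every $\kappa$-chain with gap $J$ from $x$ to $y$. Every word geodesic from $x$ to $y$ contains a subpath $\zeta$ from $B(z_0,\eta J+C)$ to $B(z_1,\eta J+C)$ with
\[
\len(\zeta)\le C(J+1)\qquad\text{and}\qquad\len_T(\zeta)\le\eta J+C.
\]
With probability at least $1-\eta$, so does the bridge from $x$ to $y$.
\end{proposition}

\begin{proof}
Let $\epsilon>0$ be small in terms of $\kappa$ and $\eta$, and put $M=2\kappa C_0/\epsilon$. Let $T\ge\max\{\kappa,4L\kappa^2,4L\kappa/(c_0\epsilon)\}$ be large enough for \eqref{e:weight}. Let $R$ be given by Lemma~\ref{l:divergence}.

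Take any path from $x$ to $y$. Stop it when it first enters $\bigcup_{b>0}B(z_b,R)$, and let $\zeta$ be the part of the stopped path from its last visit to $\bigcup_{a\le0}B(z_a,R)$ onwards. Then $\zeta$ runs from some $B(z_a,R)$ to some $B(z_b,R)$ with $a\le0<b$. Its interior points are farther than $R$ from the chain. Put $\Phi=c_0\len(\zeta)+M\len_T(\zeta)$.

Let $p$ consist of $z_a$, a $T$-coarsening of $\zeta$, and $z_b$. Let $q$ consist of $T$-coarsenings of $(z_a,\dots,z_0)$ and $(z_1,\dots,z_b)$. The only possible exceptional steps are $(z_0,z_1)$, the first two steps and the last step of $p$, and steps of $\zeta$ longer than $T$. So Lemma~\ref{l:divergence} gives
\[
\frac{b-a}{\kappa}\le\frac{2L}{T}\big(\len(\zeta)+\kappa(b-a)\big)+C_0\len_T(\zeta)+C.
\]
By our choices,
\begin{equation}\label{e:span}
b-a\le\epsilon\Phi+C\qquad\text{and}\qquad\len_T(\zeta)\le\epsilon\Phi.
\end{equation}
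The ends of $\zeta$ are within $R+\kappa(b-a)$ of $z_0$ and $z_1$. As $\epsilon$ is small, it suffices to prove $\Phi\le2C_0J+C$.

For a geodesic, $\Phi\le\kappa(b-a)+J+2R$, and the bound follows from \eqref{e:span}.
For the bridge, fix $a$ and $b$. By \eqref{e:weight}, the integral of $e^\Phi$ over the event that these indices occur is at most
\[
\sum_{u\in B(z_a,R)}\ \sum_{u'\in B(z_b,R)}\frac{G(x,u)\,C_0\,G(u',y)}{G(x,y)}\le Ce^{C_0(\kappa(b-a)+J)}.
\]
Here we used \eqref{e:harnack} and $G(x,u)G(u,y)\le G(e,e)G(x,y)$. By \eqref{e:span}, $(C_0\kappa+1)(b-a)\le\Phi/2+C$. Therefore
\[
\mathbb E\,e^{\Phi/2}\le Ce^{C_0J}\sum_{a\le0<b}e^{-(b-a)}\le Ce^{C_0J},
\]
and Markov's inequality finishes the proof.
\end{proof}

\begin{corollary}\label{c:additive}
For all $\kappa$ and $\eta>0$ there is $C$ such that, for $\rho\in\{d,d_\mu\}$ and every $\kappa$-chain with gap $J$ from $x$ to $y$,
\[
\rho(x,y)\ge\rho(x,z_0)+\rho(z_0,z_1)+\rho(z_1,y)-\eta J-C.
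\]
\end{corollary}

\begin{proof}
Apply Proposition~\ref{p:chain} with a smaller $\eta$. The case $\rho=d$ is immediate. The bridge visits $u$ and then $u'$ with probability at most $G(x,u)G(u,u')G(u',y)/G(x,y)$. Sum this over the two balls, whose size is at most exponential in their radius, and use \eqref{e:harnack}.
\end{proof}

In particular $\Psi$ is finite on transverse elements. Also, the sequences $|f^k|$ and $|f^k|_\mu$ are additive up to bounded error, so
\begin{equation}\label{e:powers}
|f^k|=k\tau(f)+O(1),\qquad|f^k|_\mu=k\tau_\mu(f)+O(1)\qquad(k\ge0).
\end{equation}

\subsection{Recurrence}
If $\Gamma<\Mod(S)$ and $X=\cC(S)$, let $d_\teich$ be the pseudo-metric on $\Gamma$ given by an orbit in Teichm\"uller space. Let $\ell_\teich$, $v_\teich$ and $\tau_\teich$ be the corresponding drift, growth rate and stable translation length. The rate $v_\teich$ is finite. See \cite{ABEM}.

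\begin{proposition}\label{p:proportional}
\leavevmode
\begin{enumerate}
\item If $h=\ell v$ for the word metric, then $\mu$ has the proportionality property.
\item If $\Gamma<\Mod(S)$ and $h=\ell_\teich v_\teich$, then $\tau_\mu(\phi)\le v_\teich\tau_\teich(\phi)$ for every pseudo-Anosov $\phi\in\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho$ be $d$ in case (1) and $d_\teich$ in case (2). Write $\rho(g)=\rho(e,g)$, let $v$ be the growth rate of $\rho$, and put $\Delta(g)=|g|_\mu-v\rho(g)$. By hypothesis, $\Delta(w_n)/n\to0$ almost surely. Since $\mu^{*l}(g)\le G(e,g)$, for every $A>0$ we have, uniformly in $l$,
\begin{equation}\label{e:subexp}
\sum_{\rho(g)\le An}\mu^{*l}(g)e^{\Delta(g)}\le G(e,e)\sum_{\rho(g)\le An}e^{-v\rho(g)}\le e^{o(n)}.
\end{equation}

\emph{Recurrence times.} Fix a loxodromic $\phi$. Fix a geodesic word for each element of $\Gamma$. This interpolates a sample path to an edge path $(z_t)_{t\in\Z}$ with $z_0=w_0=e$. Let $\Lambda_R$ be the set of sequences of increments such that
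\begin{enumerate}
\item[(a)] $d_X(e,z_t)\ge|t|/R-R$ and $d_X(e,w_t)\ge|t|/R-R$ for all $t\in\Z$;
\item[(b)] the products $(z_a,z_b)_e$, $(z_a,\phi^i)_e$ and $(\phi^{-i},z_b)_e$ are at most $R$ for all $a\le0\le b$ and $i\ge0$;
\item[(c)] in case (2), $\rho(w_a,e)+\rho(e,w_b)\le\rho(w_a,w_b)+R$ for all $a\le0\le b$.
\end{enumerate}

Almost every sequence lies in some $\Lambda_R$. Indeed, the forward and backward walks make linear progress in $X$, and they converge to independent points of $\partial X$ with non-atomic laws. See \cite[Theorems 1.1 and 1.2]{MT}. The law of large numbers gives $\sum_{|i|\le n}|g_i|=O(n)$ and $|g_{\pm n}|=o(n)$. So $z_t$ also makes linear progress and has the same limits, which gives (a) and (b).
In case (2), the two walks converge to distinct uniquely ergodic foliations \cite[Theorem 2.2.4]{KM}. Teichm\"uller segments whose ends converge to two such foliations meet a compact set along a subsequence \cite[Proposition 5.1]{Kla}. This gives (c), since the defect there is at most $2\min\{\rho(w_a),\rho(w_b)\}$.

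Fix $R\ge1/\tau_X(\phi)$ with $\Prob(\Lambda_R)>1/2$. Let $j$ be large. Let $(u,u')=(e,\phi^j)$; in case (1) we also allow $(u,u')=(\phi^j,e)$. We claim that
\begin{equation}\label{e:claim}
\Delta(u')-\Delta(u)\le C,\qquad\text{with $C$ independent of $j$.}
\end{equation}
Dividing by $j$ then proves the proposition.

Choose $N$ so that $m=\mu^{*N}$ charges both $u$ and $u'$. Group the increments into blocks of length $N$, with products $y_i=g_{(i-1)N+1}\cdots g_{iN}$. Call $i$ a \emph{recurrence time} if $y_i=u$ and the sequence obtained by deleting the $i$-th block, with the origin of time at the deletion, lies in $\Lambda_R$. These two conditions are independent. By ergodicity of the $N$-th power of the shift, recurrence times almost surely have frequency $m(u)\Prob(\Lambda_R)>m(u)/2$.

\emph{Modifying a path.} Take $k$ recurrence times in $[1,n]$, pairwise more than $D$ apart. They give a factorisation $y_1\cdots y_n=w(u)$, where
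\[
w(c)=a_0\,c\,a_1\,c\cdots c\,a_k.
\]
For $c\in\{e,\phi^j\}$, join $e$ to $w(c)$ by following the edge path through each $a_i$ and taking $j$ steps $\phi$ for each copy of $\phi^j$. Call the ends of the copies of $c$ \emph{junctions}. They cut this path into pieces.

By (b), points on the two pieces adjacent to a junction have Gromov product at most $R$ there. By (a), a portion of a piece that has $t$ steps and one end at a junction has $d_X$-displacement at least $t/R-R$. If $j$ and $D$ are large in terms of $R$, then (a) also shows that each piece between two junctions has displacement at least $R+4(R+\delta)$. Averaging the two bounds, such a piece has displacement at least $t/(2R)+2(R+\delta)$.

By \eqref{e:local}, the path centred at any junction other than its last point is a $\kappa$-chain with gap at most $\kappa$, where $\kappa$ depends only on $R$ and $\phi$. Apply Corollary~\ref{c:additive} at the junctions in turn. In both $d$ and $d_\mu$, the length of $w(c)$ differs from the sum of the lengths of its factors by at most $Ck$. In case (2), where $u=e$, condition (c) gives $\sum\rho(a_i)\le\rho(w(u))+Rk$. So in all cases
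\begin{equation}\label{e:surgery}
\begin{aligned}
|w(u')|_\mu&\ge|w(u)|_\mu+k\big(|u'|_\mu-|u|_\mu-C\big),\\
\rho(w(u'))&\le\rho(w(u))+k\big(\rho(u')-\rho(u)+C\big),
\end{aligned}
\end{equation}
with $C$ independent of $j$, $N$, $k$ and $n$.

\emph{Counting.} Fix $\epsilon>0$ with $(2D+1)\epsilon\le m(u)/4$ and $\epsilon\le m(u')$, and put $k=\lfloor\epsilon n\rfloor$. For a suitable $A$ and large $n$, the following hold together with probability at least $1/2$:
\begin{itemize}
\item there are at least $m(u)n/2$ recurrence times in $[1,n]$;
\item at most $2m(u')n$ of $y_1,\dots,y_n$ equal $u'$;
\item $|\Delta(y_1\cdots y_n)|\le k$ and $\rho(y_1\cdots y_n)\le An$.
\end{itemize}
For each tuple $(y_1,\dots,y_n)$ arising from this event, fix one sequence in the event that produces it. Choose $k$ of its recurrence times in $[1,n]$, pairwise more than $D$ apart, and replace $u$ by $u'$ at those times. There are at least $(m(u)n/4)^k/k!$ choices. Each multiplies the $m^{\otimes n}$-mass of the tuple by $(m(u')/m(u))^k$.

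A modified tuple has at most $3m(u')n$ entries $u'$, so it arises in at most $(3m(u')n)^k/k!$ ways. Hence the modified tuples have total mass at least $12^{-k}/2$. By \eqref{e:surgery}, their products satisfy $\rho=O(n)$ and $\Delta\ge k(\Delta(u')-\Delta(u)-C)$. Now \eqref{e:subexp} gives
\[
\tfrac12\,12^{-k}e^{k(\Delta(u')-\Delta(u)-C)}\le e^{o(n)}.
\]
Letting $n\to\infty$ proves \eqref{e:claim}.
\end{proof}

\subsection{Rationality of word translation lengths}
In hyperbolic groups, word translation lengths are rational with bounded denominator, by Gromov and Delzant \cite{Del}. See \cite{DG} and \cite{RST} for extensions. Our elements $g^{(k)}$ need not be uniformly Morse, and we need a denominator that does not depend on $g$.

\begin{proposition}\label{p:rational}
There is an integer $Q\ge1$ such that $Q\tau(g^{(k)})\in\Z$ for every transverse $g$ and all $k$ large in terms of $g$.
\end{proposition}

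\begin{proof}
Put $C_1=2|f|+1$. Fix an integer $T\ge\max\{|f|,6LC_1/c_f\}$, and let $R$ be given by Lemma~\ref{l:divergence}. These constants do not depend on $g$. Take $k\ge\max\{|g|,2C_0|g|/c_f\}$ large enough for \eqref{e:axis}, and put $\phi=g^{(k)}$. One period of the axis has length at most $C_1k$.

By Proposition~\ref{p:chain}, geodesics from $e$ to $\phi^n$ pass uniformly close to $\phi^j$ for $0\le j\le n$. So a limiting geodesic ray $\gamma$ passes uniformly close to all $\phi^j$ with $j\ge0$.

Fix $i\ge0$ and let $n\to\infty$. Let $p$ consist of $e$, then every $T$-th vertex of $\phi^i\gamma$ up to a point near $\phi^n$, and then $\phi^n$. Let $q$ be a $T$-coarsening of the axis from $e$ to $\phi^n$. Suppose that $m_n$ vertices of $\phi^i\gamma$ lie within $R$ of $q$. Then \eqref{e:axis} and Lemma~\ref{l:divergence} give
\[
2c_fkn\le3LC_1kn/T+C_0|g|n+C_0Tm_n+O(1).
\]
Hence $m_n\ge c_fkn/(C_0T)-O(1)$. But the $R$-neighbourhood of $q$ has at most $(3kn+1)\#B(e,R)$ points. Fix an integer $l_0>3C_0T\#B(e,R)/c_f$. It follows that two of the rays $\phi^i\gamma$ with $0\le i<l_0$ share infinitely many vertices. So $\gamma$ and $\phi^l\gamma$ do, for some $0<l<l_0$.

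At a common vertex, the arclength parameters of the two rays differ by at most $|\phi^l|$. So there is $s\in\Z$ with $\gamma(t)=\phi^l\gamma(t-s)$ for infinitely many $t$. As $\phi^l$ moves a point by $|s|$, we have $l\tau(\phi)\le|s|$. The Busemann function $b$ of $\gamma$ is $1$-Lipschitz and satisfies $b(\phi^lx)=b(x)-s$, so $l\tau(\phi)\ge|s|$. We may take $Q=l_0!$.
\end{proof}

\subsection{Ratios of Green functions}
The next lemma says that a ratio of Green functions is nearly constant around most points of a bridge, as long as it stays in a bounded range.

\begin{lemma}\label{l:flat}
For all $A,R,\eta>0$ there is $C$ with the following property. Let $x,y,y'\in\Gamma$ and $\lambda>0$, and put $r(z)=G(z,y')/G(z,y)$. Let $Z$ be the set of $z$ such that $\lambda/A\le r(z)\le\lambda A$ and $|\log r(z')-\log r(z)|>\eta$ for some $z'\in B(z,R)$. Then $\sum_{z\in Z}N_{x,y}(z)\le C$.
\end{lemma}

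\begin{proof}
Write $Pu(z)=\sum_s\mu(s)u(zs)$. Put $u=G(\cdot,y)$ and replace $r$ by $r/\lambda$, so that $Pu\le u$ and $P(ur)\le ur$. Let $w=ur/(1+r)$. The tangent line to $t\mapsto t/(1+t)$ at $t_0>0$ has non-negative coefficients, and it exceeds the function by $(t-t_0)^2/((1+t_0)^2(1+t))$. Taking $t_0=r(z)$ gives
\begin{equation}\label{e:drop}
(w-Pw)(z)\ge\sum_s\mu(s)u(zs)\frac{(r(zs)-r(z))^2}{(1+r(z))^2(1+r(zs))}.
\end{equation}
By telescoping, $\sum_zG(x,z)(w-Pw)(z)\le w(x)\le G(x,y)$.

Write each element of $B(e,R)$ as a fixed product of elements of the support of $\mu$. If $z\in Z$, then $\log r$ changes by a definite amount across some step $(z'',z''s)$ of one of these products, read from $z$. By \eqref{e:harnack}, $r(z'')$ and $r(z''s)$ lie in a fixed compact subset of $(0,\infty)$. So \eqref{e:drop} and \eqref{e:harnack} give $G(x,z)u(z)\le C\,G(x,z'')(w-Pw)(z'')$. As $d(z,z'')$ is bounded, summing over $Z$ proves the lemma.
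\end{proof}

We deduce a qualitative form of the strong Ancona inequality. See \cite{INO} for hyperbolic groups.

\begin{lemma}\label{l:memory}
For all $\kappa$ and $\eta>0$ there is $n$ with the following property. Let $(z_i)_{i\in\Z}$ satisfy $d(z_i,z_{i+1})\le\kappa$ and $d_X(z_a,z_b)\ge(b-a)/\kappa-\kappa$ for all $a<b$. If $x,x'\in\{z_i:i\le0\}$ and $y,y'\in\{z_i:i\ge n\}$, then
\[
|d_\mu(x,y)+d_\mu(x',y')-d_\mu(x,y')-d_\mu(x',y)|\le\eta.
\]
\end{lemma}

\begin{proof}
Let $0<\epsilon<1/2$ and $r=G(\cdot,y')/G(\cdot,y)$. By Proposition~\ref{p:chain} there is $R$ such that, for $0\le i<n$, each of the four bridges meets $B(z_i,R)$ with probability at least $1-\epsilon$. So $N_{x,y}(z_i)$ is bounded below. By \eqref{e:sandwich} and \eqref{e:harnack}, $r(z_i)/r(x)$ is bounded above and below.

The sequence $(z_i)$ takes each value boundedly many times. So for $n$ large, Lemma~\ref{l:flat} gives an $i$ such that $\log r$ is within $\epsilon$ of $\log r(z_i)$ on $B(z_i,R)$. By \eqref{e:sandwich}, $|\log r(x)-\log r(x')|\le2\epsilon-2\log(1-\epsilon)$. This is at most $\eta$ for small $\epsilon$.
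\end{proof}

Let $g$ be transverse and $\phi=g^{(k)}$. Apply Lemma~\ref{l:memory} to the axis of $\phi$, with $(x,x',y,y')$ equal first to $(\phi^{-j},f^{-k},\phi,e)$ and then to $(f^{-k},e,\phi,f^k)$. Uniformly in $j\ge1$, we get
\[
|\phi^{j+1}|_\mu-|\phi^j|_\mu=|\phi|_\mu+|f^{2k}|_\mu-2|f^k|_\mu+o(1)\qquad\text{as }k\to\infty.
\]
Averaging over $j$ gives
\begin{equation}\label{e:greenlength}
\tau_\mu(g^{(k)})=|g^{(k)}|_\mu+|f^{2k}|_\mu-2|f^k|_\mu+o(1).
\end{equation}
So for transverse $g,g'$, the difference $\Psi(g)-\Psi(g')$ is the limit along $\cK$ of $\tau_\mu(g^{(k)})-\tau_\mu(g'^{(k)})$. Propositions~\ref{p:proportional} and~\ref{p:rational} now yield:

\begin{corollary}\label{c:arithmetic}
If $h=\ell v$ for the word metric, then $\mu$ has the arithmeticity property, with $\alpha=v/Q$.
\end{corollary}

\section{Strict Inequality}\label{s:strict}

We prove Theorem~\ref{t:main} in the following form. When $3g-3+p\ge2$, the hypotheses hold for every finite index subgroup of $\Mod(S)$.

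\begin{theorem}\label{t:subgroup}
Let $\beta$ be an essential simple closed curve on $S$, and let $Y$ be a component of $S\setminus\beta$. Let $\Gamma<\Mod(S)$ be a finitely generated subgroup that contains
\begin{itemize}
\item a pseudo-Anosov map $f$,
\item a non-trivial power $\theta$ of the Dehn twist about $\beta$, and
\item a map $\psi$ that preserves $Y$ and is pseudo-Anosov on $Y$.
\end{itemize}
Let $\mu$ be admissible on $\Gamma$, with a super-exponential moment. Then $h<\ell v$ for every word metric on $\Gamma$, and $h<\ell_\teich v_\teich$.
\end{theorem}

We take $X=\cC(S)$ and $o=\beta$. The group $H=\langle\psi,\theta\rangle\cong\Z^2$ fixes $o$. The acylindrical action of $\Gamma$ is non-elementary, since $\Gamma$ contains a loxodromic element and is not virtually cyclic.

\subsection{Concavity along a Dehn twist}
Fix a complete marking that has $\beta$ as a base curve. For a proper essential subsurface $W$, let $d_W(x,y)$ be the diameter of the union of the projections to $\cC(W)$ of its translates by $x$ and $y$. These numbers are equivariant and satisfy the triangle inequality. By Masur-Minsky \cite[Theorems 6.12 and 3.1]{MM2}, there are constants $M_0\le C_2$ such that:
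\begin{enumerate}
\item[(P1)] The sum of those $d_W(x,y)$ that are at least $M_0$ is at most $C_2(d(x,y)+1)$. In particular, every $d_W(x,y)$ satisfies this bound.
\item[(P2)] If every vertex of some geodesic from $x\beta$ to $y\beta$ cuts $W$, then $d_W(x,y)\le M_0$.
\end{enumerate}

Let $Y'$ be the annulus about $\beta$, and let $g=\psi^m\theta^n$. The map $\psi$ is loxodromic on $\cC(Y)$ by \cite{MM1}, and $\theta$ acts trivially there. So $d_Y(e,g)\ge|m|/C-C$. Also $d_{Y'}(e,g)\ge|n|-C|m|-C$. Hence $|g|$ is comparable to $|m|+|n|$, and there is $c_1>0$ such that every long enough $g\in H$ satisfies
\begin{equation}\label{e:projection}
d_W(e,g)\ge c_1|g|\qquad\text{for some }W\in\{Y,Y'\}.
\end{equation}

A curve that does not cut such a $W$ is within distance one of $\beta$. As $(f^i\beta)$ is a quasi-geodesic, (P2) shows that $d_W(g,gf^i)=d_W(e,f^i)$ is bounded over $i\in\Z$. So for long $g\in H$ we have $d_W(f^{-a},gf^b)>M_0$ for all $a,b\ge0$. By (P2),
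\begin{equation}\label{e:aligned}
(f^{-a},gf^b)_e\le1.
\end{equation}
Thus $g$ is transverse, and $(f^{-k},\dots,f^{-1},e,g,gf,\dots,gf^k)$ is a $\kappa$-chain with centre $e$ and gap $|g|$. Here $\kappa$ is independent of $g$ and $k$. Corollary~\ref{c:additive} with $\eta=c_0/2$ gives
\begin{equation}\label{e:proper}
\Psi(g)\ge c_0|g|/2-C\qquad\text{for long }g\in H.
\end{equation}

The next proposition is a local analogue of the Choquet-Deny principle that minimal harmonic functions are eigenfunctions of central elements.

\begin{proposition}\label{p:concave}
For every $\epsilon>0$, all long enough $g\in H$ satisfy
\[
\Psi(\theta g)+\Psi(\theta^{-1}g)\le2\Psi(g)+\epsilon.
\]
\end{proposition}

\begin{proof}
Put $x=f^{-k}$, $y=gf^k$ and $J=|g|$. Let $W$ be as in \eqref{e:projection}, and fix a small $\eta<c_1/(8C_2)$. All constants below are independent of $g$ and $k$.

We first show that the bridge from $x$ to $y$ recurs to a neighbourhood of the centraliser of $\theta$. With probability at least $1-\eta$, it contains a subpath $\zeta$ as in Proposition~\ref{p:chain}. By (P1), the ends of $\zeta$ are at $d_W$-distance at least $3c_1J/4-C$.

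Take a $T'$-coarsening of $\zeta$, where $T'\ge T$. Its steps longer than $2T'$ have total $d_W$-length at most $2C_2\len_T(\zeta)\le c_1J/4+C$. Its steps with $d_W<M_0$ have total $d_W$-length at most $M_0(2\len(\zeta)/T'+1)$. We fix $T'$ so large that this is also at most $c_1J/4+C$. Each remaining step contributes at most $C_2(2T'+1)$. So, for some $c_2>0$, at least $c_2J-C$ steps $(z,z')$ satisfy $d(z,z')\le2T'$ and $d_W(z,z')\ge M_0$.

For such a step, (P1) shows that $z^{-1}W$ lies in a fixed finite set of subsurfaces. As $W$ determines $\beta$, the twist $z^{-1}\theta z$ lies in a fixed finite set. So there is $R$ such that, with probability at least $1-\eta$, the bridge makes at least $c_2J-C$ visits to
\[
V=\{z:d(z,\theta z)\le R\}.
\]

Now put $r_\pm(z)=G(z,\theta^{\pm1}y)/G(z,y)$. Invariance of $G$ gives
\[
r_+(z)=\frac{G(\theta^{-1}z,y)}{G(z,y)}\qquad\text{and}\qquad r_-(z)=\frac1{r_+(\theta z)}.
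\]
By the first identity, $|\log r_+|\le C_0R$ on $V$. Let $U=\{z:r_+(z)r_-(z)\ge e^{-\eta}\}$. By the second identity, $\log r_+(\theta z)-\log r_+(z)>\eta$ for $z\in V\setminus U$. So Lemma~\ref{l:flat} bounds the expected number of visits to $V\setminus U$ by a constant. For $J$ large, Markov's inequality then shows that the bridge meets $U$ with probability at least $1-2\eta$.

By \eqref{e:entry} and the Cauchy-Schwarz inequality,
\[
\sqrt{G(x,\theta y)G(x,\theta^{-1}y)}\ge\sum_{z\in U}F_U(x,z)\sqrt{G(z,\theta y)G(z,\theta^{-1}y)}\ge e^{-\eta/2}(1-2\eta)G(x,y).
\]
Take logarithms and let $k\to\infty$ in $\cK$. For $\eta$ small, this is the required inequality.
\end{proof}

\subsection{Proofs of Theorem~\ref{t:subgroup} and Corollary~\ref{c:braid}}

\begin{proof}[Proof of Theorem~\ref{t:subgroup}]
Suppose that $h=\ell v$ for a word metric. Fix $m$ large and consider the function $n\mapsto\Psi(\psi^m\theta^n)$ on $\Z$. Its second differences lie in $\alpha\Z$ by Corollary~\ref{c:arithmetic}. They are at most $\alpha/2$ by Proposition~\ref{p:concave}. So the function is concave. By \eqref{e:proper} it tends to $+\infty$ in both directions, a contradiction.

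Now suppose that $h=\ell_\teich v_\teich$. Fix $k$ with $d_X(e,f^k)>2(1+\delta)$, and let $\phi=\theta^nf^k$ with $n$ large. By \eqref{e:aligned}, $(\phi^{-1},\phi)_e\le1$. By \eqref{e:local} and the bound preceding it, $\phi$ is pseudo-Anosov and $(e,\phi^b)_\phi\le1+\delta$ for $b\ge1$. So geodesics from $\phi\beta$ to $\phi^b\beta$ stay at distance more than one from $\beta$. The same holds for geodesics from $\phi^{-1}\beta=f^{-k}\beta$ to $\phi^{-a}\beta$, where $a\ge1$. By (P2),
\[
d_{Y'}(\phi^{-a},\phi^b)\ge d_{Y'}(f^{-k},\theta^nf^k)-2M_0\ge n-C.
\]
Applying (P1) to $e$, $\phi^j$ and the annuli $\phi^iY'$ with $0<i<j$ gives $\tau(\phi)\ge(n-C)/C_2$. So $\tau_\mu(\phi)\ge c_0\tau(\phi)$ grows linearly in $n$.

On the other hand, $\tau_\teich(\phi)\le d_\teich(e,\theta^n)+d_\teich(e,f^k)=o(n)$, since a Dehn twist has zero translation length on Teichm\"uller space. This contradicts Proposition~\ref{p:proportional}(2).
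\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:braid}]
The quotient of $B_n$ by its centre has finite index in the mapping class group of the sphere with $n+1$ marked points. Give it the image generating set and the image distribution, with invariants $\bar h$, $\bar\ell\le\ell$ and $\bar v\le v$. A braid is determined by its image and its exponent sum. The exponent sum of $w_j$ has entropy $O(\log j)$. So $h=\bar h<\bar\ell\bar v\le\ell v$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:contracting}}
An element $f$ is \emph{strongly contracting} if $i\mapsto f^i$ is a quasi-isometric embedding and balls disjoint from $\langle f\rangle$ have uniformly bounded closest point projections to it. Choose $\pi(z)\in\Z$ so that $f^{\pi(z)}$ is closest to $z$. Strong contraction gives an integer $K$ with the following standard property. See \cite[Section 2]{ACT} and \cite[Section 2]{Yan}.
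\begin{enumerate}
\item[(SC)] If $\pi(z)\le i\le\pi(z')$ and $\pi(z')-\pi(z)\ge K$, then every geodesic between $z$ and $z'$ passes within $K$ of $f^i$.
\end{enumerate}
In particular $\pi$ is coarsely Lipschitz.

We may assume that $\Gamma$ is not virtually cyclic. Then $f$ is loxodromic for a non-elementary acylindrical action on a countable hyperbolic graph. See \cite[Theorem H]{BBF} and \cite[Theorem 1.4]{Osi}. So Section~\ref{s:derivation} applies. We assume $h=\ell v$ from now on.

Let $g$ be transverse and $\phi=g^{(k)}$. By Proposition~\ref{p:chain}, a geodesic from $\phi^{-1}$ to $\phi^j$, where $j\ge1$, passes near $f^{-k}$ and $f^k$, at a distance depending only on $g$. For large $k$ it therefore passes within $K$ of $e$, by (SC). Hence $|\phi|-2K\le\tau(\phi)\le|\phi|$. Proportionality, \eqref{e:powers} and \eqref{e:greenlength} now give
\begin{equation}\label{e:compare}
|g^{(k)}|_\mu=v|g^{(k)}|+O(1),\qquad\Psi(g)=v\big(|g^{(k)}|-2|f^k|\big)+O(1),
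\end{equation}
for $k\in\cK$ large in terms of $g$. The implied constants do not depend on $g$.

The number $\lambda(g)=\max\{0,-\pi(g),\pi(g^{-1})\}$ measures the cancellation in $f^kgf^k$. Fix $s\in\Gamma$ that fixes neither $f^+$ nor $f^-$.

\begin{lemma}\label{l:straight}
\leavevmode
\begin{enumerate}
\item For all $g$, we have $\Psi(g)\le v|g|-v\tau(f)\lambda(g)+O(1)$.
\item There is $A_0$ such that for every $g$ there are $a,b\in\{e,s\}$ with $\pi(a^{-1}g)\ge-A_0$ and $\pi(b^{-1}g^{-1})\le A_0$.
\item For every $A$ there is $A'$ such that, if $\lambda(g)\le A$ and $|g|\ge A'$, then $g$ is transverse and $\Psi(g)\ge v|g|-A'$.
\item For all $A$ and $\eta>0$ there is $R$ such that, for $g$ as in (3) and $k\in\cK$ large in terms of $g$, the bridge from $f^{-k}$ to $gf^k$ meets $B(e,R)$ with probability at least $1-\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $g$ is transverse. If $\pi(g)=-i<0$, then $d(f^{-i},g)\le|g|$, so $|g^{(k)}|\le|f^{k-i}|+|g|+|f^k|$. The same bound holds if $\pi(g^{-1})=i>0$, and trivially for $i=0$. Now use \eqref{e:powers} and \eqref{e:compare}.

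(2) Suppose that $\pi(g)$ and $\pi(s^{-1}g)$ are both at most $-i$, with $i$ large. By (SC), a geodesic from $e$ to $g$ passes within $K$ of both $f^{-i}$ and $sf^{-i}$. Comparing distances from $e$ gives $d(f^{-i},sf^{-i})\le4K+|s|$. This fails for large $i$, since $sf^-\ne f^-$. The argument for $b$ is symmetric.

(3) Let $A$ be an integer and let $k$ be large. Constants $A_1,A_2,\dots$ depend only on $A$. A geodesic from $g^{-1}$ to $f^k$ passes within $K$ of $f^A$, so $|gf^k|\ge|g|+|f^k|-A_1$. If $\pi(gf^k)\le-A-K$, then a geodesic from $g$ to $gf^k$ passes within $K$ of $f^{-A}$. This gives
\[
|f^k|\ge|g|+|gf^k|-A_1\ge2|g|+|f^k|-2A_1,
\]
which fails when $|g|>A_1$. So $\pi(gf^k)>-A-K$, and (SC) gives $|g^{(k)}|\ge2|f^k|+|g|-A_2$. Hence $g$ is transverse, and \eqref{e:compare} gives the bound.

(4) For any long $g$, take $a,b$ as in (2). Then $\lambda(a^{-1}gb)$ is uniformly bounded, so (3) gives $|a^{-1}gb|_\mu\ge\Psi(a^{-1}gb)\ge v|g|-C$. It follows that $G\le Ce^{-vd}$ for all pairs of points.

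Now let $g$ be as in (3). Put $x=f^{-k}$, $y=gf^k$ and $i=-A-2K$. By \eqref{e:compare}, $G(x,y)\ge e^{-vd(x,y)}/C$. Since $\pi(x)=-k$ and $\pi(y)>i+K$, the bridge has a step $(z,zt)$ with $\pi(z)\le i<\pi(zt)$. By (SC), geodesics from $x$ to $zt$ and from $z$ to $y$ pass within $K$ of $f^i$. Hence
\[
d(x,z)+d(zt,y)\ge d(x,y)+2|z|-3|t|-A_3.
\]
The step $(z,zt)$ occurs with probability at most $G(x,z)\mu(t)G(zt,y)/G(x,y)$. So the probability of such a step with $|z|>R$ is at most
\[
A_4\sum_{|z|>R}e^{-2v|z|}\sum_t\mu(t)e^{3v|t|}.
\]
As $v>0$, this tends to zero as $R\to\infty$.
\end{proof}

Let $(g_n)$ now denote any sequence in $\Gamma$ with $|g_n|\to\infty$, such that $\pi(a^{-1}g_n)$ and $\pi(a^{-1}g_n^{-1})$ converge in $[-\infty,\infty]$ for all $a\in\Gamma$. Put
\[
\cA=\{a:\lim\pi(a^{-1}g_n)>-\infty\},\qquad\cB=\{b:\lim\pi(b^{-1}g_n^{-1})<\infty\}.
\]
The sequence $\lambda(a^{-1}g_nb)$ is bounded if $(a,b)\in\cA\times\cB$, and tends to infinity otherwise. The next proof uses a maximum principle, in the spirit of \cite{GMM}.

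\begin{lemma}\label{l:rankone}
Let $a,a'\in\cA$ and $b,b'\in\cB$. For all large $n$,
\[
\Psi(a^{-1}g_nb)-\Psi(a^{-1}g_nb')=\Psi(a'^{-1}g_nb)-\Psi(a'^{-1}g_nb').
\]
\end{lemma}

\begin{proof}
We are free to pass to subsequences. Fix $b$ and $b'$. For each $a\in\cA$, the left side is bounded by Lemma~\ref{l:straight} and lies in $\alpha\Z$. So we may assume that it is eventually constant, equal to $\log\hat r(a)$. We must show that $\hat r$ is constant on $\cA$.

Let $\cA_0=\{a:\lim\pi(a^{-1}g_n)\ge-A_0\}$. By Lemma~\ref{l:straight}(2), it contains $z$ or $zs$ for every $z$. We claim that there is $A$ such that, for every $a\in\cA_0$, both $\lambda(a^{-1}g_nb)$ and $\lambda(a^{-1}g_nb')$ are eventually at most $A$. The lower bound on $\pi(a^{-1}g_nb)$ holds because $\pi$ is coarsely Lipschitz. Next, fix an integer $i\ge\lim\pi(b^{-1}g_n^{-1})$. If $\pi(b^{-1}g_n^{-1}a)\ge i+K$, then a geodesic of length $|a|$ from $b^{-1}g_n^{-1}$ passes within $K$ of $f^i$. This is impossible for large $n$. The same applies to $b'$, which proves the claim. By Lemma~\ref{l:straight}(1) and (3), $\hat r$ is bounded on $\cA_0$.

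Put $y_n=g_nbf^{k_n}$ and $y_n'=g_nb'f^{k_n}$. We choose $k_n\in\cK$ growing so fast that $y_n,y'_n\to\infty$ and that, for each $a\in\cA$,
\[
G(af^{-k_n},y_n')/G(af^{-k_n},y_n)\to\hat r(a),
\]
and Lemma~\ref{l:straight}(4) eventually applies to $a^{-1}g_nb$ and $a^{-1}g_nb'$ with $k=k_n$. Thus the bridges from $af^{-k_n}$ to $y_n$ and to $y_n'$ eventually meet $B(a,R)$ with probability at least $1-\eta$. Here $R$ depends on $\eta$ and $a$, but only on $\eta$ if $a\in\cA_0$.

By \eqref{e:sandwich} and \eqref{e:harnack}, $G(e,y_n')/G(e,y_n)$ is bounded above and below. So we may assume that the positive limits
\[
u(z)=\lim\frac{G(z,y_n)}{G(e,y_n)},\qquad u'(z)=\lim\frac{G(z,y_n')}{G(e,y_n)}
\]
exist. They are $\mu$-harmonic, by \eqref{e:harnack} and dominated convergence. For $r=u'/u$, inequality \eqref{e:sandwich} gives
\begin{equation}\label{e:boundary}
(1-\eta)\min_{B(a,R)}r\le\hat r(a)\le(1-\eta)^{-1}\max_{B(a,R)}r.
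\end{equation}
As $\log r$ is Lipschitz and $\hat r$ is bounded on $\cA_0$, the number $M=\sup r$ is finite.

The function $w=Mu-u'$ is harmonic and non-negative, so $w(z)\ge e^{-d_\mu(z,z')}w(z')$. Hence
\[
M-r(z')\le e^{2C_0d(z,z')}(M-r(z)).
\]
So $r$ is arbitrarily close to $M$ on arbitrarily large balls. By \eqref{e:boundary}, $\sup_{\cA_0}\hat r=M$. Since $\log\hat r$ takes values in $\alpha\Z$, the supremum is attained at some $a\in\cA_0$.

Put $x_n=af^{-k_n}$ and $U=B(a,R)$. For $z\in U$, the numbers $\omega_n(z)=F_U(x_n,z)G(e,y_n)/G(x_n,y_n)$ are bounded in $n$. By \eqref{e:entry},
\[
\limsup_n\sum_U\omega_nu\le1\qquad\text{and}\qquad\liminf_n\sum_U\omega_nu'\ge(1-\eta)M.
\]
So $\limsup\sum_U\omega_nw\le\eta M$. On the other hand, $w(z)\ge w(a)G(z,a)/G(e,e)$ and \eqref{e:entry} give
\[
\sum_U\omega_nw\ge w(a)\,\frac{N_{x_n,y_n}(a)}{G(e,e)}\,\frac{G(e,y_n)}{G(a,y_n)}.
\]
The case $\eta=1/2$ bounds $N_{x_n,y_n}(a)$ below, independently of $\eta$. Letting $\eta\to0$, we get $w(a)=0$. Hence $r=M$ everywhere, and $\hat r=M$ on $\cA$ by \eqref{e:boundary}.
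\end{proof}

To finish the proof of Theorem~\ref{t:contracting}, put
\[
D(x,y)=\max\big\{\Psi(a^{-1}b):a\in\{x,xs\},\ b\in\{y,ys\}\big\}.
\]
This function is left-invariant. By Lemma~\ref{l:straight}, there is $C_3$ such that $|D-vd|\le C_3$ on all sufficiently distant pairs. We claim that there is $R_1$ such that
\begin{equation}\label{e:mixed}
D(x,y)+D(x',y')=D(x,y')+D(x',y)
\end{equation}
whenever $d(x,x')\le1$, $d(y,y')\le1$ and $d(x,y)\ge R_1$.

If not, there are counterexamples with $x=e$, $y=g_n$ and $y'=g_nt$, where $x'$ and $t$ are fixed and $(g_n)$ is as above. The four maxima involve the numbers $\Psi(a^{-1}g_nb)$ for finitely many pairs $(a,b)$. By Lemma~\ref{l:straight}(1), pairs outside $\cA\times\cB$ do not attain the maxima for large $n$. By Lemma~\ref{l:rankone}, on the remaining pairs $\Psi(a^{-1}g_nb)$ is a function of $a$ plus a function of $b$. The maximum of such a sum over a product set is the sum of the maxima. So \eqref{e:mixed} holds for large $n$, a contradiction.

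Enlarge $R_1$ so that $|D-vd|\le C_3$ at distances at least $R_1$, and fix an integer $l>C_3/v$. Let $z$ be a vertex of a geodesic from $x$ to $y$. Suppose that some edge path $q$ from $x$ to $y$ avoids $B(z,l+R_1)$. Let $z_-$ and $z_+$ be the points of the geodesic at distance $l$ before and after $z$. Summing \eqref{e:mixed} over the edges of $[z_-,z_+]$ and the edges of $q$ gives
\[
0=D(z_-,y)+D(z_+,x)-D(z_-,x)-D(z_+,y)\ge4vl-4C_3>0.
\]
So every path from $x$ to $y$ meets $B(z,l+R_1)$. By Manning's bottleneck criterion \cite[Theorem 4.6]{Man}, the Cayley graph is quasi-isometric to a tree. A finitely generated group with this property is virtually free. See \cite[Chapter 20]{DK}. \qed

\end{document}
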